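\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{natbib}
\usepackage{mdframed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calS}{\mathcal{S}}

\title{Hypergraph Maximal Independent Set is in NC.\\ Know when to give up!}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximal independent set of any hypergraph with $n$ vertices and $m$ edges can be found deterministically in polylogarithmic time on polynomially many processors. This answers a question that goes back to the work of Karp, Upfal, and Wigderson in the 1980s. Polylogarithmic time was known only for special classes of hypergraphs, even with randomization. The best general bounds were roughly $\sqrt n$, due to Karp, Upfal, and Wigderson, and $\exp(O(\log(mn)/\log\log(mn)))$, due to Harris. Our algorithm has capped counters resembling those that Chakrabarty and Makarychev used for streaming Correlation Clustering. Its analysis is short and elementary.
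\end{abstract}

\section{Introduction}
This paper gives a deterministic parallel algorithm for the Maximal Independent Set (MIS) problem in hypergraphs. The input is a set of vertices $V$ and a list $E$ of nonempty subsets of $V$, called edges. The \emph{rank} is the size of the largest edge. A set $C\subseteq V$ is \emph{independent} if it contains no edge. An independent set $C$ \emph{blocks} a vertex $v\notin C$ if $C\cup\{v\}$ contains an edge. A vertex is \emph{undecided} if it is neither in $C$ nor blocked by $C$. The task is to find an independent set that leaves no vertex undecided.

The complement of such a set is an inclusion-minimal hitting set. The problem is therefore the same as pruning a set cover until no set is redundant, or finding a prime implicant of a monotone CNF formula. Sequentially, a single greedy scan solves it. Whether it can be solved in polylogarithmic parallel time has been open since the work of \citet*{KUW88}; see also the survey by \citet*{KR90}.

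For graphs, \citet*{KW85} placed the problem in NC, and \citet*{Luby86} and \citet*{ABI86} found simpler and faster algorithms. For arbitrary hypergraphs, \citet*{KUW88} gave a randomized algorithm with $O(\sqrt n)$ rounds. \citet*{BL90} and \citet*{DKK92} reached polylogarithmic time for rank $3$. \citet*{Kelsen92} proved that the randomized Beame--Luby algorithm takes polylogarithmic time for every constant rank, and \citet*{BGHS14} used it to get time $n^{o(1)}$ when there are not too many edges. Later, \citet*{Harris19} improved the time for rank $r$ to about $(\log n)^{2^r}$ and derandomized the algorithm. He also obtained time $\exp(O(\log(mn)/\log\log(mn)))$ for all hypergraphs. To our knowledge, these are the best previous bounds.

The obstacle in this line of work is that accepting a vertex shrinks the edges that contain it. Thus, a sparse instance can become dense again, which never happens in graphs. Keeping all degrees under control is what puts $2^r$ in the exponent.

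\paragraph{Our Results.} We prove that the problem is in NC, with no restriction on the rank. We do not keep degrees under control. Instead, we give up, for a while, on the vertices that cause trouble, and we pay for them with a potential function.

The idea of giving up comes from the streaming algorithm of \citet*{CM23} for Correlation Clustering. They run the random greedy MIS process that underlies the \textsc{Pivot} algorithm of \citet*{ACN08}. Every vertex counts the sampled neighbours that failed to settle it, and the algorithm gives up on the vertex when this counter reaches a cap. The loss is bounded by showing that a progress term minus a counter term does not decrease in expectation. We also use capped counters and a potential of this form, although none of their lemmas applies directly. Two features are new. We keep counters for sets of vertices and for all sampling rates at once. We also let the counters drain, so that a vertex can come back.

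\paragraph{Parallel Model.} We work in the EREW PRAM model, and every edge is given as a list of its vertices. A search problem is in NC if a deterministic algorithm solves it in polylogarithmic time on polynomially many processors. The exponents in our bounds are large, and we have not tried to reduce them.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds a maximal independent set of any hypergraph with $n$ vertices and $m$ edges in time $\log^{O(1)}(n+m)$ on $(n+m)^{O(1)}$ processors.
\end{theorem}

\subsection{Related Work}
Polylogarithmic time was also known for linear hypergraphs \citep*{LS97} and for hypergraphs of polylogarithmic arboricity \citep*{GKL96}. When the input is given only by an independence oracle, \citet*{KUW88} showed that $\widetilde\Omega(n^{1/3})$ rounds are necessary. Hence, our algorithm has to use the explicit list of edges.

On graphs, the parallel depth of the random greedy process was analyzed by \citet*{BFS12} and \citet*{FN18}. \citet*{DMM24} truncated this process to get parallel, local, and dynamic algorithms for Correlation Clustering.

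Several of our tools are borrowed. Scaling the degree of a set $S$ by a factor exponential in $|S|$ is in the spirit of the normalized degrees of \citet*{BL90} and the spread measures of \citet*{Talagrand10}. Forbidding a popular subset in place of the edges that contain it is familiar from the container method \citep*{BMS15,ST15}. Raising weights until constraints become tight, and replacing a maximum by a soft maximum, are standard in parallel packing algorithms \citep*{LN93,Young01}. Our derandomization combines the small-bias spaces of \citet*{NN93} with repeated halving and moment bounds, as in \citet*{BR91} and \citet*{MNN94}.

\section{Parallel Algorithm}
Fix a power of two $r=O(\log(n+m))$ such that $2^r\ge 8(n+m)$. We take $r$ larger than a suitable absolute constant, and all numerical inequalities below are meant for such $r$. We call a computation \emph{fast} if it is deterministic and takes time $r^{O(1)}$ on $2^{O(r)}$ processors. We call a hypergraph \emph{small} if it has rank at most $r$, at most $2^r$ vertices, and at most $2^r$ edges.

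Our main routine, Algorithm~1 (see Figure~\ref{fig:alg}), takes a small hypergraph and decides half of its vertices. In its description and analysis, $n$ is the number of vertices of that hypergraph. We derive Theorem~\ref{thm:main} from it below.

Informally, Algorithm~1 grows an independent set $C$ by sampling batches of vertices. It makes no attempt to resolve conflicts inside a batch. It abandons enough vertices to destroy all conflicts and accepts the rest. If too many vertices would be abandoned, it does not sample at all. Instead, it puts weight on the edges that are responsible, which raises the counters of their vertices. A vertex whose counter is at the cap is not sampled at this rate, but it may still be sampled at half the rate. When that happens, we move weight from its edges to edges that have just gained a vertex in $C$. The caps limit the total weight, and an edge can gain a vertex at most $r$ times. So neither kind of step can go on for long.

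We now make this precise. For a function $f:E\to\mathbb R_{\ge0}$ and a set $S\subseteq V$, let
$$f[S]=\sum_{e\in E:\,e\supseteq S}f(e)\qquad\text{and}\qquad |f|=\sum_{e\in E}f(e).$$
For a function $a$ on vertices, let $a(B)=\sum_{v\in B}a(v)$. We write $v$ for $\{v\}$ and $S+v$ for $S\cup\{v\}$. Let $\calS$ be the family of all nonempty sets $S$ such that $S\subseteq e\setminus C$ for some edge $e$. It has at most $2^{2r}$ members, and it shrinks as $C$ grows.

There are $2r$ \emph{levels} $j=0,\dots,2r-1$. Level $j$ has a sampling rate $b_j=2^{-j}$ and edge weights $y_j:E\to\mathbb R_{\ge0}$. The \emph{counter} of a set $S\in\calS$ at level $j$ is
$$K_j(S)=\frac{y_j[S]}{(r^8b_j)^{|S|-1}}.$$
In particular, $K_j(v)=y_j[v]$. We let $K_j(S)=0$ if $S$ lies in no edge. The cap equals $1$, so the set of vertices available at level $j$ is
$$U_j=\{v\in V\setminus C: K_j(v)<1\}.$$
We also let $U_{-1}=\varnothing$ and $\gamma=r^{-35}$.

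\begin{figure}[t]
\begin{mdframed}[linewidth=0.5pt]
\textbf{Initialization}
\begin{itemize}[noitemsep,nolistsep]
\item Let $C=\varnothing$ and $y_j=0$ for all levels $j$.
\item While more than $n/2$ vertices are undecided, make a \emph{step}, which consists of the three phases below. Then return $C$.
\end{itemize}
\textbf{Level selection phase}
\begin{itemize}[noitemsep,nolistsep]
\item Pick a level $j$ with $|U_j\setminus U_{j-1}|\ge n/(4r)$. Let $U=U_j$ and $b=b_j$.
\end{itemize}
\textbf{Packing phase}
\begin{itemize}[noitemsep,nolistsep]
\item Let $z(e)=2^{-r}b^r$ for edges $e\subseteq C\cup U$, and $z(e)=0$ for all other edges. Call a set $S\in\calS$ \emph{tight} if $z[S]\ge\frac12(rb)^{|S|-1}$.
\item While there are edges $e\subseteq C\cup U$ that contain no tight set, double $z(e)$ for all such edges simultaneously.
\end{itemize}
\textbf{Update phase}
\begin{itemize}[noitemsep,nolistsep]
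\item If $|z|\ge n/r^4$, add $z$ to $y_j$. This is a \emph{charging step}.
\item Otherwise, this is a \emph{pivot step}:
\begin{itemize}[noitemsep,nolistsep]
\item Choose a batch $B\subseteq U$. If $j=0$, let $B=U$. If $j\ge1$, apply Lemma~\ref{lem:batch} to the functions in \eqref{eq:a} and \eqref{eq:P}.
\item Abandon the vertices of all tight sets $S\subseteq B$. Let $A$ be the rest of $B$. Add $A$ to $C$.
\item If $j\ge1$, multiply $y_{j-1}(e)$ by $1-\gamma|e\cap U|+\frac{\gamma}{b}|e\cap A|$ for every edge $e$.
\end{itemize}
\end{itemize}
\end{mdframed}
\caption{Algorithm 1, which decides half of the vertices of a small hypergraph}
\label{fig:alg}
\end{figure}

Algorithm~1 never deletes an edge or a vertex. A blocked vertex may belong to $U$, and an abandoned vertex may be sampled again. The weights stay nonnegative because $\gamma r\le1$.

The reader should think of the batch as a \emph{$b$-random} subset of $U$, which contains every vertex independently with probability $b$. The next lemma, proved in Section~\ref{sec:batch}, supplies a deterministic substitute.

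\begin{lemma}\label{lem:batch}
Let $|U|\le2^r$ and $b=2^{-h}$ for an integer $0\le h\le2r$. Suppose that we are given the following, with all numbers having $r^{O(1)}$ bits:
\begin{itemize}[noitemsep]
\item a function $P(B)=\sum_Tc_T\one(T\subseteq B)$ with $2^{O(r)}$ terms, where $T\subseteq U$, $|T|\le r$, and $\sum_T|c_T|\le2^{10r}$;
\item at most $2^{3r}$ functions $a_i:U\to[0,8]$ with $b\cdot a_i(U)\le1$.
\end{itemize}
Let $\E[P]$ be the mean of $P$ on a $b$-random subset of $U$. A fast computation finds a set $B\subseteq U$ such that $P(B)\ge\E[P]-2^{-r}$ and $a_i(B)\le r^7$ for all $i$.
\end{lemma}

We first check that the steps are cheap and that they keep $C$ independent.

\begin{lemma}\label{lem:basic}
The set $C$ is always independent. Every packing phase ends after at most $3r^2$ iterations, and at its end
\begin{equation}\label{eq:z}
z[S]\le(rb)^{|S|-1}\qquad\text{for all }S\in\calS.
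\end{equation}
\end{lemma}
\begin{proof}
Suppose that $C$ is independent at the beginning of a step. Initially $z[S]\le b^r$, so \eqref{eq:z} holds. If $S$ is tight, no edge containing it is doubled. If $S$ is not tight, then $z[S]$ at most doubles and still satisfies \eqref{eq:z}. Every edge $e$ has a vertex $v\notin C$, so $z(e)\le z[v]\le1$. Tight sets stay tight. Hence, an edge doubled in the last iteration was doubled in all iterations. It started with weight at least $2^{-3r^2}$, which bounds their number.

Now suppose that a pivot step creates an edge $e\subseteq C\cup A$. Then $e\subseteq C\cup U$, so $e$ contains a tight set $S$. This set is nonempty and disjoint from $C$, so $S\subseteq A\subseteq B$. But then the vertices of $S$ were abandoned, a contradiction.
\end{proof}

Apart from the call to Lemma~\ref{lem:batch}, a step consists of $r^{O(1)}$ rounds of sums and comparisons over $2^{O(r)}$ numbers. The weights are dyadic rationals, and their length grows by $O(r^2)$ bits per step. Therefore, any run with $r^{O(1)}$ steps is fast. In Section~\ref{sec:steps}, we show that every step can be carried out and that there are at most $24r^{39}$ steps. Given this, we can prove the theorem.

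\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain an independent set $I$ of the input hypergraph, starting from $I=\varnothing$. Let $W\ne\varnothing$ be the set of undecided vertices. The \emph{residual edges} are the sets $e\setminus I$ with $e\subseteq I\cup W$. A set $C\subseteq W$ contains no residual edge if and only if $I\cup C$ is independent.

For every residual edge $f$ with $|f|>r$, fix a subset $f'\subseteq f$ of size $r$. Apply Lemma~\ref{lem:batch} to $W$ with $b=1/2$, no functions $a_i$, and
$$P(B)=|B|-|W|\sum_{f:\,|f|>r}\one(f'\subseteq B).$$
We have $\E[P]\ge|W|(1/2-m2^{-r})\ge3|W|/8$, so we obtain a set $W'$ with $P(W')\ge|W|/4$. This set has at least $|W|/4$ vertices. It contains no $f'$, since otherwise $P(W')\le0$. Thus, the residual edges inside $W'$ form a small hypergraph on $W'$.

Run Algorithm~1 on this hypergraph and add its output to $I$. The set $I$ stays independent, decided vertices stay decided, and at least $|W|/8$ more vertices become decided. After $O(\log n)$ repetitions, no vertex is undecided.
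\end{proof}

\subsection{Number of Steps}\label{sec:steps}
We measure progress by the total weight on the edges, where an edge counts more if more of its vertices have been accepted:
$$Y=\sum_{j}\sum_{e\in E}y_j(e)\,(1+|e\cap C|).$$
We measure the counters by a soft maximum. Let $\lambda=3r$ and
$$\sigma=\frac1\lambda\ln\Big(\exp(3\lambda)+\sum_j\sum_{S\in\calS}\exp(\lambda K_j(S))\Big).$$
Then $\sigma\ge3$, and no counter exceeds $\sigma$. Our potential function is
$$\Phi=|C|+Y-6r^2n\cdot\sigma.$$
At the start, all counters are $0$. So $\sigma\le4$ and $\Phi\ge-24r^2n$.

\begin{lemma}\label{lem:bounded}
We always have $\Phi<0$. If $\Phi\ge-24r^2n$ at the beginning of a step, then all counters are at most $8$, and some level $j$ satisfies $|U_j\setminus U_{j-1}|\ge n/(4r)$.
\end{lemma}
\begin{proof}
Every edge has a vertex outside $C$. Hence, $1+|e\cap C|\le r$ and $|y_j|\le\sum_{v\notin C}y_j[v]\le n\sigma$. Summing over the $2r$ levels, we get $Y\le2r^2n\sigma$. Also, $|C|\le n\le r^2n\sigma$. Thus, $\Phi\le-3r^2n\sigma<0$. If $\Phi\ge-24r^2n$, the same inequality gives $\sigma\le8$.

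Consider the last level $L=2r-1$ and an undecided vertex $v$. Since $v$ is not blocked, every edge containing $v$ has another vertex $u\notin C$. Therefore,
$$K_L(v)\le\sum_{u\notin C+v}y_L[\{u,v\}]\le2^r\cdot8r^8b_L<1.$$
So $U_L$ contains all undecided vertices, and $|U_L|>n/2$. The $2r$ sets $U_j\setminus U_{j-1}$ cover $U_L$, and one of them has at least $n/(4r)$ vertices.
\end{proof}

We will show that a step which begins with all counters at most $8$ can be carried out and increases $\Phi$ by at least $n/r^{37}$. By Lemma~\ref{lem:bounded} and induction, this applies to every step. As $\Phi$ stays between $-24r^2n$ and $0$, there are at most $24r^{39}$ steps.

Below, a prime marks the value of a quantity after the step. We begin with charging steps, which is where the cap is used.

\begin{lemma}
A charging step increases $\Phi$ by at least $n/r^{37}$.
\end{lemma}
\begin{proof}
The term $Y$ grows by at least $|z|\ge n/r^4$. By \eqref{eq:z}, the counter of a set $S$ with $|S|\ge2$ grows by at most $r^{-7(|S|-1)}\le r^{-7}$. The counter $K_j(v)$ of a vertex changes only if $v\in U$. Such a counter was below the cap, and $z[v]\le1$, so $K_j'(v)<2$. These vertices contribute at most $n\exp(2\lambda)\le2^{-r}\exp(3\lambda)$ to $\exp(\lambda\sigma')$. Hence,
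$$\exp(\lambda\sigma')\le(1+2^{-r})\exp(\lambda r^{-7})\exp(\lambda\sigma),$$
and $\sigma'\le\sigma+2r^{-7}$. We get $\Phi'-\Phi\ge n/r^4-12n/r^5\ge n/r^{37}$.
\end{proof}

We turn to pivot steps. The number of vertices abandoned in a batch $B$ is at most
$$X(B)=\sum_{S\text{ tight}}|S|\cdot\one(S\subseteq B).$$
All tight sets lie in $U$, because $z$ is supported on edges inside $C\cup U$.

\begin{lemma}\label{lem:abandon}
In a pivot step, a $b$-random set $B\subseteq U$ satisfies $\E[X(B)]\le6bn/r^3$.
\end{lemma}
\begin{proof}
A tight set $S$ satisfies $b^{|S|}\le2b\,z[S]\,r^{-(|S|-1)}$. Thus,
\begin{align*}
\E[X(B)]&\le2b\sum_ez(e)\sum_{\varnothing\ne S\subseteq e\setminus C}|S|\,r^{-(|S|-1)}\\
&=2b\sum_ez(e)\,|e\setminus C|\Big(1+\frac1r\Big)^{|e\setminus C|-1}\le6rb\,|z|.
\end{align*}
In a pivot step, $|z|<n/r^4$.
\end{proof}

The following lemma completes the analysis of Algorithm~1.

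\begin{lemma}
If all counters are at most $8$ at the beginning of a pivot step, then the step can be carried out and increases $\Phi$ by at least $n/r^{37}$.
\end{lemma}
\begin{proof}
If the weights are held fixed, enlarging $C$ cannot decrease $Y$. It also cannot increase $\sigma$, since it only removes sets from $\calS$. For $j=0$, the weights do not change, $b=1$, and $B=U$. By Lemma~\ref{lem:abandon}, the term $|C|$ grows by at least $n/(4r)-6n/r^3$, which is enough.

Let $j\ge1$. Write $y=y_{j-1}$, $K=K_{j-1}$, and $p=r^8b_{j-1}=2r^8b$, so that $K(S)=y[S]/p^{|S|-1}$. We bound the changes in $Y$ and in the counters for an arbitrary batch, and then we choose the batch. For $v\in U$, let
$$g(v)=\sum_{e\ni v}y(e)\,(2+|e\cap C|).$$
Since $y[v]\le8$, we have $0\le g(v)\le9r$. Define
$$G(B)=\frac{\gamma n}{4r}+\gamma\Big(\frac{g(B)}b-g(U)\Big)-\frac{9r\gamma}{b}X(B).$$

\begin{claim}\label{cl:Y}
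For every batch $B\subseteq U$, we have $Y'-Y\ge G(B)$.
\end{claim}
\begin{proof}
The contributions of levels other than $j-1$ do not decrease. Fix an edge $e$ and let $w=1+|e\cap C|$. After the step, its contribution at level $j-1$ is
$$y(e)\Big(1-\gamma|e\cap U|+\frac\gamma b|e\cap A|\Big)\big(w+|e\cap A|\big)
\ge y(e)\Big(w-\gamma|e\cap U|\,w+\frac\gamma b|e\cap A|\,(w+1)\Big).$$
Here we used that $1-\gamma|e\cap U|\ge0$ and $|e\cap A|^2\ge|e\cap A|$. We subtract the old contribution $y(e)w$ and sum over all edges. This gives
$$Y'-Y\ge\frac\gamma b\,g(A)-\gamma\sum_{v\in U}\big(g(v)-y[v]\big).$$
Every vertex of $U_j\setminus U_{j-1}$ has reached the cap at level $j-1$. By the choice of $j$, we get $\sum_{v\in U}y[v]\ge n/(4r)$. Finally, $g(A)\ge g(B)-9rX(B)$.
\end{proof}

For every set $S$ that belongs to $\calS$ at the beginning of the step, define $a_S:U\to[0,8]$ by
\begin{equation}\label{eq:a}
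a_S(v)=K(S+v)\ \text{ if }v\notin S,\qquad a_S(v)=0\ \text{ if }v\in S.
\end{equation}
Edges have at most $r$ vertices, so $\sum_{v\in U\setminus S}y[S+v]\le r\,y[S]$. Hence, $b\cdot a_S(U)\le brK(S)/p\le1$. Let
$$\Delta_S(B)=2\gamma r^8\big(a_S(B)-b\cdot a_S(U)\big).$$

\begin{claim}\label{cl:K}
For every batch $B\subseteq U$ and every set $S$ that remains in $\calS$ after the step, we have $K'(S)\le K(S)+\Delta_S(B)$.
\end{claim}
\begin{proof}
Such a set is disjoint from $A$, so $A\subseteq B\setminus S$. Summing the update rule over all edges $e\supseteq S$, we get
$$y'[S]\le y[S]-\gamma\sum_{v\in U\setminus S}y[S+v]+\frac\gamma b\sum_{v\in B\setminus S}y[S+v].$$
Now divide by $p^{|S|-1}$ and use that $y[S+v]/p^{|S|-1}=p\,a_S(v)=2r^8b\,a_S(v)$.
\end{proof}

We now choose the batch. Let $\pi_S=\exp(\lambda K(S)-\lambda\sigma)$. These numbers sum to at most $1$. The algorithm computes dyadic approximations $\tilde\pi_S\ge0$ with $|\tilde\pi_S-\pi_S|\le2^{-3r}$, each in time $r^{O(1)}$, and lets
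\begin{equation}\label{eq:P}
P(B)=G(B)-6r^2n\sum_{S\in\calS}\tilde\pi_S\,\Delta_S(B).
\end{equation}
On a $b$-random set, $g(B)/b-g(U)$ and all $\Delta_S(B)$ have mean zero. So, by Lemma~\ref{lem:abandon},
$$\E[P]\ge\frac{\gamma n}{4r}-\frac{54\gamma n}{r^2}\ge\frac{n}{5r^{36}}.$$
The function $P$ has a constant term, a term for each vertex of $U$, and a term for each tight set. These are at most $2^{3r}$ terms, and every coefficient has absolute value at most $2^{3r}$. Thus, Lemma~\ref{lem:batch} applies. It returns a batch $B$ such that
$$P(B)\ge\frac{n}{5r^{36}}-2^{-r}\qquad\text{and}\qquad|\Delta_S(B)|\le2\gamma r^{15}=2r^{-20}\ \text{ for all }S\in\calS.$$

Counters at levels other than $j-1$ do not change, and sets that leave $\calS$ no longer contribute to $\sigma$. By Claim~\ref{cl:K},
$$\exp(\lambda\sigma'-\lambda\sigma)\le1+\sum_{S\in\calS}\pi_S\big(\exp(\lambda\Delta_S(B))-1\big).$$
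We use the inequalities $\ln(1+x)\le x$ and $\exp(x)-1\le x+x^2$, the latter for $|x|\le1$, and obtain
$$\sigma'-\sigma\le\sum_{S\in\calS}\pi_S\,\Delta_S(B)+4\lambda r^{-40}\le\sum_{S\in\calS}\tilde\pi_S\,\Delta_S(B)+13r^{-39}.$$
Together with Claim~\ref{cl:Y}, this yields
\[\Phi'-\Phi\ge P(B)-\frac{78n}{r^{37}}\ge\frac{n}{5r^{36}}-2^{-r}-\frac{78n}{r^{37}}\ge\frac n{r^{37}}.\qedhere\]
\end{proof}

\subsection{Batch Selection}\label{sec:batch}
Only Lemma~\ref{lem:batch} is left to prove. A multiset $\Omega\subseteq\{-1,1\}^U$ is \emph{$\varepsilon$-biased} if a uniformly random $\xi\in\Omega$ satisfies $|\E[\prod_{v\in T}\xi_v]|\le\varepsilon$ for every nonempty $T\subseteq U$. We use the following result of \citet*{NN93} and \citet*{AGHP92}: an $\varepsilon$-biased multiset of size $(|U|/\varepsilon)^{O(1)}$ can be listed deterministically in time $\log^{O(1)}(|U|/\varepsilon)$ on $(|U|/\varepsilon)^{O(1)}$ processors.

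Consider a polynomial in $\xi$ whose coefficients have absolute values summing to $D$. By the definition, its mean over $\Omega$ differs from its mean over independent uniform signs by at most $\varepsilon D$.

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Let $\Omega$ be $\varepsilon$-biased with $\varepsilon=2^{-31r}$. We halve the set $U$ a total of $h$ times. For $0\le t\le h$, let
$$P_t(Q)=\sum_Tc_T\,2^{-(h-t)|T|}\,\one(T\subseteq Q)\qquad\text{and}\qquad M_t=r^6\,2^{h-t}\Big(1+\frac1r\Big)^t.$$
We construct sets $U=B_0\supseteq B_1\supseteq\dots\supseteq B_h$ such that
$$a_i(B_t)\le M_t\ \text{ for all }i,\qquad\text{and}\qquad P_{t+1}(B_{t+1})\ge P_t(B_t)-5\cdot2^{-2r}.$$
The first condition holds for $t=0$, since $a_i(U)\le2^h$. The set $B=B_h$ will satisfy the lemma, because $P_0(U)=\E[P]$, $P_h=P$, $5h\cdot2^{-2r}\le2^{-r}$, and $M_h\le r^7$.

Suppose that $B_t$ has been found. For $\xi\in\Omega$, let $Q_\xi=\{v\in B_t:\xi_v=1\}$. Call $\xi$ \emph{bad} if $a_i(Q_\xi)>M_{t+1}$ for some $i$. Fix $i$ and let $Z=\sum_{v\in B_t}a_i(v)\xi_v$. Then $a_i(Q_\xi)=(a_i(B_t)+Z)/2$. So the bound for $a_i$ can fail only if $Z>M_t/r$.

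Let $d$ be the smallest even integer with $r^d\ge2^{15r}$. Then $r^d\le2^{16r}$ and $d\le r$. For independent signs, Khintchine's inequality gives
$$\E[Z^d]\le\Big(d\sum_{v\in B_t}a_i(v)^2\Big)^{d/2}\le(8dM_t)^{d/2}.$$
Over $\Omega$, this moment is larger by at most $\varepsilon M_t^d$. Since $M_t\ge r^6$, Markov's inequality gives
$$\Pr_{\xi\in\Omega}\big(Z>M_t/r\big)\le\Big(\frac{8dr^2}{M_t}\Big)^{d/2}+\varepsilon r^d\le r^{-d}+\varepsilon r^d\le2\cdot2^{-15r}.$$
By the union bound over $i$, the fraction of bad $\xi$ is at most $\beta=2\cdot2^{-12r}$.

For $T\subseteq B_t$, we have $\one(T\subseteq Q_\xi)=\prod_{v\in T}(1+\xi_v)/2$. The coefficients of this polynomial are nonnegative and sum to $1$, and its mean over independent signs is $2^{-|T|}$. Hence, the mean of $P_{t+1}(Q_\xi)$ over $\Omega$ is at least $P_t(B_t)-\varepsilon2^{10r}$. Since $|P_{t+1}|\le2^{10r}$ everywhere, some $\xi$ that is not bad satisfies
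$$P_{t+1}(Q_\xi)\ge P_t(B_t)-(\varepsilon+2\beta)\,2^{10r}\ge P_t(B_t)-5\cdot2^{-2r}.$$
We test all $2^{O(r)}$ vectors $\xi\in\Omega$ in parallel and let $B_{t+1}=Q_\xi$ for such a vector. Each of the $h\le2r$ halvings is fast.
\end{proof}

\end{document}
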